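# A counting Borsuk–Ulam theorem: Tverberg partitions, graph colorings and Gromov's overlap constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound from below the number of facets on which an equivariant map from a join of copies of $\mathbb F_q$ must vanish. This has three consequences.

1. Any $n=(d+1)(r-1)+1$ points in $\mathbb R^d$ have at least $(e/\pi-o(1))^n((r-1)!)^d$ Tverberg partitions as $r\to\infty$. This is Sierksma's conjecture with an asymptotically sharp exponent. Earlier bounds gave roughly its square root.
2. The constant in Bárány's first selection lemma and in Gromov's topological overlap theorem is at least $\pi^{-d-1}$, and hence is $e^{-\Theta(d)}$. Earlier lower bounds were $e^{-\Theta(d\log d)}$.
3. Engström's conjecture on Tverberg graphs holds, with the sharp condition $q>2\Delta$.

## 1. Results

Throughout, $d\ge1$ and $m=d+1$. Let $\Sigma_n$ be the simplex with vertex set $[n]$, and let $f:\Sigma_n\to\mathbb R^d$ be continuous. A coloring of $[n]$ with $r$ colors is a *Tverberg coloring* if all color classes are nonempty and the images of the faces they span have a common point. The number $\mathrm{Tv}(f)$ of unordered Tverberg partitions is the number of Tverberg colorings divided by $r!$.

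For $n=m(r-1)+1$, a Tverberg coloring exists if $f$ is affine (Tverberg) or if $r$ is a prime power (Bárány–Shlosman–Szűcs, Özaydin, Volovikov). For other $r$ and large $d$, a continuous map may have none [BFZ2].

### The number of Tverberg partitions

Sierksma conjectured in 1979 that $\mathrm{Tv}(f)\ge((r-1)!)^d$ for affine $f$, and gave an example attaining this value. It corresponds to $((1+o(1))\,r/e)^n$ Tverberg colorings.

For $r=p^\alpha$, the known lower bound on the number of Tverberg colorings is $r\,(r/(\alpha+1))^{\lceil (n-1)/2\rceil}$. It is due to Vučić and Živaljević [VŽ] for primes and to Hell [H1] for prime powers. M. and P. Blagojević [BB1] recently obtained comparable bounds for affine maps and all $r$. For large $r$ and $d$, these bounds are roughly the square root of the conjectured one.

**Theorem A.** *Let $r\ge2$, $n=m(r-1)+1$, and let $f:\Sigma_n\to\mathbb R^d$ be continuous.*

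1. *If $r$ is a prime power, then $f$ has at least $\frac2\pi(r/\pi)^n$ Tverberg colorings.*
2. *If $f$ is affine and $p\le r$ is prime, then $f$ has at least $\pi^{-n-1}p^{m(p-1)+1}$ Tverberg colorings.*

*Consequently, as $r\to\infty$, uniformly in $d$,*
$$\min_{f\text{ affine}}\mathrm{Tv}(f)\ \ge\ \Big(\frac e\pi-o(1)\Big)^n((r-1)!)^d\ =\ ((r-1)!)^{(1-O(1/\log r))\,d}.$$

### The overlap constant

Let $c_d^{\rm top}$ be the supremum of the constants $c$ such that, for every continuous $f:\Sigma_\nu\to\mathbb R^d$, some point lies in the images of $c\binom\nu m-O(\nu^d)$ faces of dimension $d$. Let $c_d$ be the corresponding constant for affine maps. Bárány's first selection lemma [Ba] says that $c_d>0$. Gromov [Gr] proved the lower bound, and Bukh, Matoušek and Nivasch [BMN] the upper bound, in
$$\frac{2d}{(d+1)\,(d+1)!}\ \le\ c_d^{\rm top}\ \le\ c_d\ \le\ \frac{m!}{m^m}.$$
The improvements in [MW, KMS] leave the lower bound at $e^{-\Theta(d\log d)}$. Matoušek and Wagner [MW] showed that Gromov's cofilling estimate alone cannot gain more than a factor of about $d$.

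**Theorem B.** *Let $f:\Sigma_\nu\to\mathbb R^d$ be continuous, and let $v_1,\dots,v_m$ be independent uniform random vertices. There is a point $y\in\mathbb R^d$ with*
$$\Pr\big[y\in f(\mathrm{conv}\{v_1,\dots,v_m\})\big]\ \ge\ \Big(\frac e\pi\Big)^m\frac{m!}{m^m}.$$
*Hence $\sqrt{2\pi m}\,\pi^{-m}\le c_d^{\rm top}\le c_d\le(1+o(1))\sqrt{2\pi m}\,e^{-m}$, and both constants are $e^{-\Theta(d)}$.*

### Tverberg graphs

Let $q$ be a prime power and $G$ a graph on $m(q-1)+1$ vertices with maximum degree $\Delta$. Following Hell [H2], one asks for a Tverberg $q$-coloring that is a proper coloring of $G$.

Engström [En] proved that $q>\Delta(\Delta+1)$ suffices, and conjectured that $q>K\Delta$ suffices for an absolute constant $K$. Engström and Norén [EN] proved this for $q>K_\varepsilon\Delta$ and large $d,\Delta$, when the number of vertices is increased by a factor $1+\varepsilon$. The conjecture was recently confirmed for graphs whose blocks are chordal graphs or cycles [BB2].

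**Theorem C.** *Let $q$ be a prime power and $G$ a graph on $[n]$ with $q>2\Delta$. More generally, assume only that every subgraph $H\subseteq G$ with an edge has an edge $uv$ with $\deg_Hu+\deg_Hv<q$.*

1. *If $n=m(q-1)+1$, every continuous $f:\Sigma_n\to\mathbb R^d$ has a Tverberg $q$-coloring that is proper for $G$.*
2. *If $q$ divides $r$ and $n=m(r-1)+1$, every affine $f$ has a Tverberg $r$-coloring that is proper for $G$.*

*The condition $q>2\Delta$ is sharp for every $q$ and $d$. If $a,b\ge1$ and $a+b=q$, the conclusion of (1) fails for $K_{a,b}$ together with isolated vertices, even for affine maps.*

We do not prove the exact form of Sierksma's conjecture, nor that $c_d=m!/m^m$. In both problems the remaining asymptotic gap is $\pi$ versus $e$. For $r\le3$, Theorem A gives nothing new.

### The main theorem

Let $q=p^\alpha$ and let $E$ be the additive group of $\mathbb F_q$. Let $J_n=E^{*n}$ be the $n$-fold join, with $E$ acting by simultaneous translation. We write its points as $[t,x]$, where $t\in\Sigma_n$, $x\in E^n$, and $x_v$ is ignored when $t_v=0$. Its facets are the colorings $x\in E^n$. Put
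$$\langle a\rangle=\frac{\sin(\pi a/q)}{\sin(\pi/q)},\qquad \kappa_q=\frac{\langle q/p\rangle}{q/p}=\frac{p\sin(\pi/p)}{q\sin(\pi/q)}.$$
Then $\kappa_q>2/\pi$ always, and $\kappa_p=1$.

**Theorem D.** *Let $n\ge2$, and let $U$ be a real representation of $E$ of dimension $n-1$ with no nonzero fixed vector. Let $\Phi:J_n\to U$ be continuous and equivariant, and put*
$$S=\{x\in E^n:\ \Phi[t,x]=0\text{ for some }t\}.$$
*Let $G$ be a graph on $[n]$, and let $a_1,\dots,a_n\in\{0,\dots,q-2\}$. Suppose that every subgraph $H\subseteq G$ with an edge has an edge $uv$ with*
$$a_u+a_v+\deg_Hu+\deg_Hv<q.\tag{1}$$
*Then $S$ contains at least $\kappa_q\prod_v\langle a_v+1\rangle$ proper colorings of $G$.*

The number $\langle\lceil q/2\rceil\rangle$ equals $1/\sin(\pi/q)$ for even $q$ and $1/(2\sin(\pi/2q))$ for odd $q$, so it exceeds $q/\pi$. Taking $G$ edgeless and $a_v=\lceil q/2\rceil-1$ gives
$$|S|\ \ge\ \kappa_q\,(q/\pi)^n.\tag{2}$$

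The proof uses the polynomial method. A space of polynomials of bounded degree is a modular representation of $E$. Section 2 shows, roughly, that restriction to $S$ can destroy only the free part of this representation. Section 3 shows that the remaining part is large.

## 2. The topological step

Let $K=\overline{\mathbb F}_p$. Modules are finite-dimensional $KE$-modules, and tensor products are over $K$ with the diagonal action. We use the following standard facts; see [Br] for Tate cohomology.

- Free, projective and injective modules coincide.
- The tensor product of a free module with any module is free.
- $\widehat H^0(E;\mathrm{Hom}_K(X,X'))$ is $\mathrm{Hom}_E(X,X')$ modulo the maps that factor through a free module.

Let $V_a\subset K[x]$ be the module of polynomials of degree at most $a$, with $E$ acting by translation. For $a\le q-1$ it embeds in the module $R$ of all functions $E\to K$, which is free. We identify $V_{h_1}\otimes\dots\otimes V_{h_n}$ with the polynomials in $x_1,\dots,x_n$ of degree at most $h_v$ in each $x_v$.

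**Proposition 1.** *Let $S$ be as in Theorem D. Let $M=\bigotimes_vV_{h_v}$ with $0\le h_v\le q-1$, and let $M_0\subseteq M$ be the submodule of polynomials vanishing on $S$. Let $P$ be a module that is free over every proper subgroup of $E$. Then the inclusion $M_0\otimes P\to M\otimes P$ factors through a free module.*

*Proof.* Put $N=n-1$, and let $\iota:M_0\to M$ be the inclusion.

**Step 1: reduction to the Euler class.** Let $\mathbb S$ be the unit sphere of $U$ for an invariant inner product. Give it a finite $E$-CW structure. Its cellular chains form an exact sequence
$$0\to K\to C_{N-1}(\mathbb S)\to\dots\to C_0(\mathbb S)\to K\to0.\tag{3}$$
The left term is $\widetilde H_{N-1}(\mathbb S;K)$, which is a trivial module because $E$ is a $p$-group. Let $\xi\in\mathrm{Ext}^N_{KE}(K,K)=H^N(E;K)$ be the class of (3).

Since $\mathbb S$ has no fixed point, each $C_j(\mathbb S)$ is a sum of modules $K[E/E']$ with $E'\ne E$. Suppose a module $Z$ is free over every proper subgroup. Then $K[E/E']\otimes Z\cong\mathrm{Ind}_{E'}^EZ$ is free, so tensoring (3) with $Z$ makes all middle terms free. Multiplication by $\xi$ is, up to sign, the iterated connecting map of that sequence. It is therefore an isomorphism
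$$\widehat H^0(E;Z)\to H^N(E;Z).$$

Apply this to $Z=\mathrm{Hom}_K(M_0\otimes P,M\otimes P)$. We see that it suffices to prove $\xi\cdot(\iota\otimes1_P)=0$. Tensoring with $P$ commutes with multiplication by $\xi$, so it suffices to prove
$$\xi\cdot\iota=0\quad\text{in }\mathrm{Ext}^N_{KE}(M_0,M).\tag{4}$$

**Step 2: a representative of $\xi$ supported on $S$.** The complex $J_n$ is free, $N$-dimensional and $(N-1)$-connected. Its chain complex is thus the part in degrees $\le N$ of a free resolution $C_\bullet$ of $K$.

Let $Y\subseteq J_n$ be the union of the closed facets not in $S$. The map $\Phi/|\Phi|:Y\to\mathbb S$ is equivariantly homotopic to a cellular map. Regard (3) as a resolution of $K$ whose term in degree $N$ is $K$. The cellular map gives an augmentation-preserving chain map from $C_\bullet(Y)$ to this resolution, and this chain map is zero in degree $N$.

Each $C_j(Y)$ has a free complement in $C_j$, and (3) is exact. Hence the chain map extends to $C_\bullet$, degree by degree. Its component $c:C_N\to K$ is a cocycle representing $\xi$. Orienting facets by the order of $[n]$, we may view $c$ as an invariant function $E^n\to K$. By construction, $c$ vanishes outside $S$.

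**Step 3: multiplying by $c$.** The dual complex $C^\bullet=\mathrm{Hom}_K(C_\bullet,K)$ is an injective resolution of $K$. For $B\subseteq[n]$ define two spaces of functions on $E^n$:
$$F_B=\bigotimes_{v\in B}R\otimes\bigotimes_{v\notin B}V_0,\qquad D_B=\bigotimes_{v\in B}R\otimes\bigotimes_{v\notin B}V_{h_v}.$$
For $j\le N$ we have $C^j=\bigoplus_{|B|=j+1}F_B$. The differentials between these terms are alternating sums of the inclusions $F_B\subseteq F_{B\cup\{v\}}$.

Define $D^j=\bigoplus_{|B|=j+1}D_B$, with differentials given by the same formula. The complex
$$0\to M\to D^0\to\dots\to D^N$$
is the tensor product of the $n$ two-term complexes $V_{h_v}\hookrightarrow R$. By the Künneth formula it is exact except at $D^N$. Each $D_B$ with $B\neq\emptyset$ has a tensor factor $R$, so it is free. The complex therefore extends to an injective resolution $D^\bullet$ of $M$.

Pointwise multiplication maps $F_B\otimes M$ to $D_B$ and commutes with the inclusions. It defines a chain map $C^j\otimes M\to D^j$ for $j\le N$, lying over the identity of $M$. This extends to a map of injective resolutions $C^\bullet\otimes M\to D^\bullet$.

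In the first resolution, $\xi\cdot\iota$ is represented by the homomorphism $g\mapsto c\otimes g$ on $M_0$. In the second, it is therefore represented by the pointwise product $g\mapsto cg$. This product is zero, because $g$ vanishes on $S$ and $c$ vanishes outside $S$. This proves (4). ∎

## 3. The algebraic step

Let $\mathrm{Nm}\in KE$ be the sum of all group elements.

**Lemma 2.** *Let $X_0\subseteq X$ be modules such that the inclusion factors through a free module. If $Q$ is a direct summand of $X$ annihilated by $\mathrm{Nm}$, then $\dim(X/X_0)\ge\dim Q$.*

*Proof.* Factor the inclusion as $X_0\xrightarrow{\varphi}I\xrightarrow{\psi}X$ with $I$ free. As $I$ is injective, we may extend $\varphi$ to $X$. Let $\mathrm{pr}:X\to Q$ be the projection. Then $\theta=\mathrm{pr}-\mathrm{pr}\,\psi\varphi$ vanishes on $X_0$.

Let $\mathfrak m\subset KE$ be the augmentation ideal, which is nilpotent. The elements of $I$ annihilated by $\mathrm{Nm}$ are exactly those of $\mathfrak mI$. Thus $\varphi(Q)\subseteq\mathfrak mI$, and so $\mathrm{pr}\,\psi\varphi(Q)\subseteq\mathfrak mQ$. It follows that $\theta|_Q$ is the identity minus a nilpotent map. Hence $\theta$ induces a surjection $X/X_0\to Q$. ∎

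To find large summands $Q$ we use the algebraic group $SL_2$ over $K$. Homogenization identifies $V_a$ with the $SL_2$-module of binary forms of degree $a$. The group $E$ acts through the unitriangular matrices with entries in $\mathbb F_q$.

A rational $SL_2$-module is *tilting* if it and its dual have filtrations whose factors are of the form $V_a$. Write $L(j)$ for the simple module of highest weight $j$, $X^{[1]}$ for the Frobenius twist, and $\mathrm{ch}\,X\in\mathbb Z[z^{\pm1}]$ for the character. For example, $\mathrm{ch}\,V_a=z^a+z^{a-2}+\dots+z^{-a}$. We need three classical facts [Ja, Chapters II.3, II.4 and II.E], [Do].

- **(T1)** Direct sums, direct summands, duals and tensor products of tilting modules are tilting. Every extension of a tilting module by a tilting module splits. The indecomposable tilting modules are $T(j)$, $j\ge0$, and the weights of $T(j)$ lie in $[-j,j]$.
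- **(T2)** For $0\le i<p$ and $j\geq 0$ we have $L(i)=V_i=T(i)$ and $L(i+pj)=L(i)\otimes L(j)^{[1]}$. Also $L(p^j-1)=V_{p^j-1}$.
- **(T3)** For $0\le b<p$ and $l\ge0$ we have $T(p-1+b+pl)=T(p-1+b)\otimes T(l)^{[1]}$. For $0<b<p$ we have $\mathrm{ch}\,T(p-1+b)=(z^b+z^{-b})\,\mathrm{ch}\,V_{p-1}$.

From now on let $P=V_{q/p-1}$ and $\zeta=e^{\pi i/q}$, so that $\mathrm{ch}\,V_a(\zeta)=\langle a+1\rangle$. If $q$ is prime, $P$ is the trivial module and can be ignored.

The next lemma is essentially known. Tensoring with $P$ is a device from the construction of the higher Verlinde categories [BEO, Co]. The growth of the non-free part of tensor powers is studied in [BS].

**Lemma 3.**

(a) *$P$ is free over every proper subgroup of $E$.*

(b) *If $a_1,\dots,a_n<q$, then $V_{a_1}\otimes\dots\otimes V_{a_n}\otimes P$ is tilting.*

(c) *If $a,b\ge1$ and $a+b<q$, multiplication by $x-y$ gives a split injection $V_{a-1}\otimes V_{b-1}\otimes P\to V_a\otimes V_b\otimes P$.*

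(d) *Every tilting module $T$ has a direct summand $Q$ annihilated by $\mathrm{Nm}$ with $\dim Q\ge|\mathrm{ch}\,T(\zeta)|$.*

*Proof.* (a) It suffices to treat a subgroup $E'$ of order $q/p$. By interpolation, restriction is an isomorphism from $P$ to the functions on $E'$. These form the regular representation of $E'$.

(b) We first show by induction on $j$ that $L(i)\otimes L(p^j-1)$ is tilting for $i<p^{j+1}$. The case $j=0$ is in (T2). For $j>0$, write $i=i_0+pi'$ with $0\le i_0<p$. By (T2),
$$L(i)\otimes L(p^j-1)=T(i_0)\otimes T(p-1)\otimes\big(L(i')\otimes L(p^{j-1}-1)\big)^{[1]}.$$
By induction the module in parentheses is a sum of modules $T(l)$. So the right side is tilting by (T3) and (T1).

Taking $j=\alpha-1$ shows that $L(i)\otimes P$ is tilting for $i<q$. The composition factors of $V_a$ are modules $L(i)$ with $i\le a$. By (T1), $V_a\otimes P$ is therefore tilting for $a<q$.

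Finally, $P$ is a direct summand of $P\otimes P^*\otimes P$, through coevaluation and evaluation. So $X\otimes X'\otimes P$ is a summand of $(X\otimes P)\otimes P^*\otimes(X'\otimes P)$. It is thus tilting whenever $X\otimes P$ and $X'\otimes P$ are. Induction on $n$ proves (b).

(c) There is an exact sequence of $SL_2$-modules
$$0\to V_{a-1}\otimes V_{b-1}\xrightarrow{\ x-y\ }V_a\otimes V_b\xrightarrow{\ y=x\ }V_{a+b}\to0.$$
The first map is equivariant because $x-y$ homogenizes to a $2\times2$ determinant. After tensoring with $P$, the outer terms are tilting by (b), so the sequence splits.

(d) We claim that $\mathrm{ch}\,V_{p^k-1}$ divides $\mathrm{ch}\,T(j)$ whenever $j\ge p^k-1$. This is trivial for $k=0$. For $k>0$ write $j=p-1+b+pl$ with $0\le b<p$; then $l\ge p^{k-1}-1$. The claim follows by induction from (T3) and the identity
$$\mathrm{ch}\,V_{p^k-1}(z)=\mathrm{ch}\,V_{p-1}(z)\ \mathrm{ch}\,V_{p^{k-1}-1}(z^p).$$
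Since $\langle q\rangle=0$, we get $\mathrm{ch}\,T(j)(\zeta)=0$ for $j\ge q-1$.

Decompose $T$ into modules $T(j)$, and let $Q$ be the sum of those with $j\le q-2$. Then $\dim Q\ge|\mathrm{ch}\,Q(\zeta)|=|\mathrm{ch}\,T(\zeta)|$.

It remains to check that $\mathrm{Nm}$ annihilates $Q$. The unitriangular matrix with entry $t$ acts on $T(j)$ as a polynomial $\sum_it^i\partial_i$, where $\partial_i$ shifts weights by $2i$. Thus $\partial_i=0$ for $i>j$. Since $\sum_{t\in\mathbb F_q}t^i=0$ for $0\le i\le q-2$, the element $\mathrm{Nm}$ acts as zero on $T(j)$ for $j\le q-2$. ∎

## 4. Proof of Theorem D

Put $h_v=a_v+\deg_Gv$. Then $h_v\le q-2$: if $v$ is not isolated, apply (1) to the star at $v$. Let
$$A=\bigotimes_vV_{a_v},\qquad M=\bigotimes_vV_{h_v}.$$
Let $\mu:A\to M$ be multiplication by the graph polynomial $\prod_{uv\in G,\ u<v}(x_u-x_v)$. As in [AT], the point of this polynomial is that it vanishes exactly on the improper colorings.

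We first show that $\mu\otimes1_P$ is a split injection. By repeatedly deleting an edge satisfying (1), we can order the edges so that the $i$-th edge satisfies (1) in the graph formed by the first $i$ edges. Multiply by the factors $x_u-x_v$ in this order. After tensoring with $P$, each step is a map from Lemma 3(c) tensored with an identity map. So the composite has a left inverse.

Let $S_G\subseteq S$ be the set of proper colorings in $S$. It is invariant under $E$. Let $A_0\subseteq A$ be the submodule of polynomials vanishing on $S_G$. Then $\mu(A_0)\subseteq M_0$. By Proposition 1 and Lemma 3(a), the restriction of $\mu\otimes1_P$ to $A_0\otimes P$ factors through a free module. Composing with the left inverse shows that the inclusion $A_0\otimes P\to A\otimes P$ does too.

The module $A\otimes P$ is tilting by Lemma 3(b). Lemmas 2 and 3(d) now give
$$\dim(A/A_0)\cdot\frac qp\ \ge\ |\mathrm{ch}(A\otimes P)(\zeta)|\ =\ \langle q/p\rangle\prod_v\langle a_v+1\rangle.$$
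Since $A/A_0$ is a space of functions on $S_G$, we have $|S_G|\ge\dim(A/A_0)$. ∎

## 5. Continuous maps

**Proof of Theorems A(1) and C(1).** We use the standard test map. Let $q$ be a prime power and $n=m(q-1)+1$. For $t\in\mathbb R^n_{\ge0}$ put $|t|=\sum_v t_v$ and
$$\hat f(t)=|t|\,\big(f(t/|t|),1\big)\in\mathbb R^m,\qquad \hat f(0)=0.$$
Given $[t,x]\in J_n$ and $c\in E$, let $t^c$ be obtained from $t$ by setting the coordinates with $x_v\ne c$ to zero. Define
$$\Phi[t,x]=\Big(\hat f(t^c)-\frac1q\sum_{c'\in E}\hat f(t^{c'})\Big)_{c\in E}\in W^m,$$
where $W\subset\mathbb R^E$ is the sum-zero subspace. This map is continuous and equivariant. The representation $W^m$ has dimension $n-1$ and no nonzero fixed vector.

If $\Phi[t,x]=0$, then $|t^c|=1/q$ for all $c$ and the points $f(qt^c)$ coincide. So every element of $S$ is a Tverberg coloring. Now (2) gives A(1), and Theorem D with all $a_v=0$ gives C(1). ∎

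If $q>2\Delta$, we may instead take $a_v=\lceil q/2\rceil-1-\Delta$. This gives at least $\frac2\pi\langle\lceil q/2\rceil-\Delta\rangle^n$ proper Tverberg colorings.

**Sharpness in Theorem C.** Use Sierksma's configuration. Place a cluster of $q-1$ points at each of the $m$ vertices of a $d$-simplex, and one more point at its center. Consider a Tverberg coloring whose common point has barycentric coordinates $(y_1,\dots,y_m)$.

Suppose $y_j>0$. Each of the $q-1$ classes avoiding the center must then meet cluster $j$. So each contains exactly one point of that cluster, and the class of the center contains none. That class therefore gives the center positive weight, which forces every $y_i$ to be positive. Hence each cluster is distributed bijectively among the same $q-1$ classes.

Put the two sides of $K_{a,b}$ in two different clusters. Since $a+b>q-1$, some class meets both sides, and the coloring is not proper. Taking $a=\lfloor q/2\rfloor$ and $b=\lceil q/2\rceil$ gives a counterexample of maximum degree $\lceil q/2\rceil$. ∎

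## 6. Proof of Theorem B

A continuous map can have very many different Tverberg points, so we cannot apply the pigeonhole principle to them directly. Instead we fix $f$, blow up its vertices, and let the number of colors tend to infinity.

Fix $f:\Sigma_\nu\to\mathbb R^d$, and let $\rho$ be the maximum over $y$ of the probability in the theorem. Call a family of faces of $\Sigma_\nu$ *pierced* if their images have a common point. There are at most $2^{2^\nu}$ families. By compactness there is $\eta>0$ such that a family is pierced whenever some point is within distance $\eta$ of all its images.

Let $p$ be a large prime and $n=m(p-1)+1=mp-d$. Choose $\tau:[n]\to[\nu]$ with all fibers of size at most $b=\lceil n/\nu\rceil$. Extend it affinely to $\Sigma_n\to\Sigma_\nu$.

**General position.** There is a continuous $g:\Sigma_n\to\mathbb R^d$, uniformly within $\eta$ of $f\circ\tau$, with the following property. If $B_1,\dots,B_j\subseteq[n]$ are disjoint and nonempty, and the $g$-images of their faces have a common point, then
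$$\sum_{i=1}^j(m-|B_i|)\le d.\tag{5}$$

To construct $g$, take a polynomial map $g_0$ within $\eta/2$ of $f\circ\tau$. For $z\in(\mathbb R^d)^n$ put $g_z(t)=g_0(t)+\sum_vt_vz_v$. Fix points $t^i$ in the faces spanned by the $B_i$. As their supports are disjoint, the equations $g_z(t^1)=\dots=g_z(t^j)$ confine $z$ to an affine subspace of codimension $(j-1)d$. The union of these subspaces over all choices of the $t^i$ is semialgebraic, of dimension at most
$$nd-(j-1)d+\sum_i(|B_i|-1)=nd+d-\sum_i(m-|B_i|).$$
This is less than $nd$ when (5) fails. So $g=g_z$ works for almost every small $z$.

**Counting.** Consider a Tverberg $p$-coloring of $g$ with classes $B_1,\dots,B_p$. We have $\sum_{i=1}^p(m-|B_i|)=d$. If one class had more than $m$ elements, the other classes would violate (5). Hence at least $p-d$ classes have exactly $m$ elements. By the choice of $\eta$, the faces spanned by the sets $\tau(B_i)$ form a pierced family $\mathcal F$.

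There are at most $2^{2^\nu}p^d$ ways to choose $\mathcal F$ and a set of $p-d$ colors whose classes have size $m$. Fix these choices. At most $\rho\nu^m$ ordered $m$-tuples from $[\nu]$ span a face in $\mathcal F$.

Order the elements within each of the $p-d$ chosen classes, which can be done in $(m!)^{p-d}$ ways. This gives a sequence of $m(p-d)$ distinct elements of $[n]$. There are at most $(\rho\nu^m)^{p-d}$ possibilities for its image under $\tau$. Each image lifts to at most $(b!)^\nu$ sequences of distinct elements. The remaining $n-m(p-d)=d^2$ vertices can be colored in at most $d^{d^2}$ ways.

Comparing with Theorem A(1), we get
$$\frac2\pi\Big(\frac p\pi\Big)^{mp-d}\ \le\ 2^{2^\nu}p^d\,d^{d^2}\Big(\frac{\rho\nu^m}{m!}\Big)^{p-d}(b!)^\nu.$$
With $d$ and $\nu$ fixed, Stirling's formula gives $(b!)^\nu=\big(\frac{mp}{e\nu}\big)^{mp}p^{O(1)}$. Take $p$-th roots, divide by $p^m$, and let $p\to\infty$. We obtain
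$$\pi^{-m}\le\frac{\rho}{m!}\Big(\frac me\Big)^m,$$
which is the claimed bound on $\rho$.

Only $O(\nu^d)$ of the $m$-tuples have a repeated vertex. Together with $m!\ge\sqrt{2\pi m}\,(m/e)^m$, this gives the lower bound on $c_d^{\rm top}$. The upper bound is that of [BMN]. ∎

## 7. Affine maps with any number of parts

The idea of writing $r=kq+s$ and letting $E$ act on $kq$ of the colors is from [BB1]. We implement it by a direct reduction to Theorem D. The reduction combines a Shapley–Folkman argument with an extra test function, in the spirit of the constraint method [BFZ1].

**Proposition 4.** *Let $r=kq+s$ with $k\ge1$ and $s\ge0$, let $n=m(r-1)+1$, and let $f:\Sigma_n\to\mathbb R^d$ be affine. Use the color set $([k]\times E)\sqcup\{k+1,\dots,k+s\}$. For some $\epsilon\in\{0,1\}$ there is a map $\Phi:J_{n+\epsilon}\to U$ as in Theorem D with the following property. For every $x\in S$, the map $f$ has a Tverberg coloring in which*

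- *at most $sm$ vertices have colors in $\{k+1,\dots,k+s\}$, and*
- *every other vertex $v$ has a color in $[k]\times\{x_v\}$.*

*Proof.* Put $b_v=(f(v),1)\in\mathbb R^m$ and $\ell=(k+s-1)m$. Choose $\epsilon$ so that $\ell+\epsilon$ is even. Let $w_i=q$ for $i\le k$ and $w_i=1$ for $k<i\le k+s$. For an $n\times(k+s)$ matrix $\lambda$ define
$$\beta_i(\lambda)=\frac1{w_i}\sum_v\lambda_{vi}b_v,\qquad \Lambda(\lambda)=\Big(\big(\textstyle\sum_i\lambda_{vi}\big)_{v\in[n]},\ (\beta_i-\beta_1)_{i\ge2}\Big)\in\mathbb R^n\times\mathbb R^\ell.$$

The images under $\Lambda$ of the matrix units generate a pointed cone. This cone contains $(t,0)$ for every $t\in\mathbb R^n_{\ge0}$, as one sees by taking $\lambda_{vi}=w_it_v/r$. Triangulate the cone using these generators, and expand $(t,0)$ in the generators of a simplicial cone containing it. This gives a continuous map $t\mapsto\lambda(t)\ge0$ with $\Lambda(\lambda(t))=(t,0)$.

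The nonzero entries of $\lambda(t)$ correspond to linearly independent vectors in $\mathbb R^{\mathrm{supp}\,t}\times\mathbb R^\ell$. So there are at most $|\mathrm{supp}\,t|+\ell$ of them. Each row indexed by $\mathrm{supp}\,t$ has at least one, so at most $\ell$ rows have more than one.

For $t\in\Sigma_{n+\epsilon}$ put $\lambda=\lambda(t_1,\dots,t_n)$ and $\sigma_v=t_v-\max_i\lambda_{vi}$ for $v\le n$. If $\epsilon=1$, put $\sigma_{n+1}=t_{n+1}$. Then at most $\ell+\epsilon$ of the numbers $\sigma_v$ are nonzero.

Fix a nontrivial character $\chi:E\to\mathbb C^*$, and let $E$ act on $U'=\mathbb C^{(\ell+\epsilon)/2}$ through $\chi$. Choose generic vectors $z_1,\dots,z_{n+\epsilon}\in U'$. Then for every $x$, any $\ell+\epsilon$ or fewer of the vectors $\chi(x_v)z_v$ are linearly independent over $\mathbb R$. Define
$$\Phi[t,x]=\bigg(\Big(\sum_{v\le n,\ x_v=c}\lambda_{vi}b_v-\beta_i(\lambda)\Big)_{i\le k,\ c\in E},\ \ \sum_v\sigma_v\,\chi(x_v)z_v\bigg)\in W^{km}\oplus U'.$$
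This is well defined and continuous because $0\le\lambda_{vi},\sigma_v\le t_v$, and it is equivariant. The target has no nonzero fixed vector. Its dimension is $km(q-1)+\ell+\epsilon=n+\epsilon-1$.

Suppose $\Phi[t,x]=0$. By linear independence, all $\sigma_v$ vanish. Thus $t_1+\dots+t_n=1$, and each row $v$ of $\lambda$ has at most one nonzero entry. Let $i(v)$ be its column, with $i(v)=1$ for a zero row. Give $v$ the color $(i(v),x_v)$ if $i(v)\le k$, and the color $i(v)$ otherwise.

For each of the $r$ colors, the sum of $t_vb_v$ over its class equals $\beta_1(\lambda)$. The last coordinate of this vector must be $1/r$, so we have a Tverberg coloring. By Carathéodory's theorem we can shrink each of the last $s$ classes to at most $m$ vertices while keeping the common point. Give each discarded vertex $v$ the color $(1,x_v)$. ∎

**Proof of Theorem C(2).** Take $s=0$ and $k=r/q$. Add an isolated vertex to $G$ if $\epsilon=1$. By Theorem D with all $a_v=0$, some $x\in S$ is proper. In the resulting Tverberg coloring each $v$ has a color in $[k]\times\{x_v\}$, so that coloring is proper too. ∎

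**Proof of Theorem A(2).** Take $q=p$, $k=1$ and $s=r-p$. By (2), $|S|\ge(p/\pi)^{n+\epsilon}$. A Tverberg coloring obtained from $x\in S$ determines all but at most $sm+\epsilon$ coordinates of $x$. So the number of Tverberg colorings is at least
$$(p/\pi)^{n+\epsilon}\,p^{-sm-\epsilon}\ \ge\ \pi^{-n-1}p^{\,n-sm}\ =\ \pi^{-n-1}p^{\,m(p-1)+1}.$$

For the final assertion of Theorem A, let $p$ be the largest prime not exceeding $r$. The prime number theorem with its classical error term gives $s=o(r/\log r)$. Since $sm\le ns/(r-1)$, the bound above is at least $((1-o(1))\,r/\pi)^n$, uniformly in $d$. By Stirling's formula, $r!\,((r-1)!)^d=((1+o(1))\,r/e)^n$, also uniformly in $d$. Dividing the two estimates completes the proof. ∎
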